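# Convergence and sharp thresholds for reaction–diffusion equations in higher dimensions, without compact support

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bounded nonnegative solutions of $u_t=\Delta u+f(u)$, with $f(0)=0>f'(0)$, in dimension $N\ge2$. The initial data are only assumed to tend to zero at infinity. If the zeros of $f$ are simple, every such solution on $\mathbb R^N$ converges to a single steady state. For every $C^1$ nonlinearity, the threshold between vanishing and spreading is sharp, and the threshold solution converges to one ground state. In a half-space with a Dirichlet or Robin condition the threshold is again sharp. There the threshold solution either stays localized or escapes as a single bump, at distance $\frac12\ln t-\frac{N-1}4\ln\ln t+O(1)$ from the boundary.

## 1. Results

Let $N\ge2$, and let $\Omega$ be $\mathbb R^N$ or $\mathbb H=\{(x',x_N):x_N>0\}$. Consider
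$$u_t=\Delta u+f(u)\ \text{ in }\Omega,\qquad u=b\,\partial_Nu\ \text{ on }\partial\Omega,\qquad u(\cdot,0)=u_0\in X. \tag{1.1}$$
Here $b\ge0$, and $X$ is the set of bounded nonnegative functions that tend to $0$ at infinity. We always assume
$$f\in C^1([0,\infty)),\qquad f(0)=0,\qquad f'(0)=-1 .$$
Any negative value of $f'(0)$ reduces to $-1$ by scaling. Put $F(s)=\int_0^sf$.

A *ground state* is a positive, radially decreasing solution of $\Delta U+f(U)=0$ on $\mathbb R^N$ that tends to $0$. A bounded solution of (1.1) *vanishes* if it tends to $0$ uniformly. It *spreads* if $\liminf_{t\to\infty}u\ge W$ locally uniformly, for a steady state $W$ of the following kind. On $\mathbb R^N$, $W\equiv\gamma$. On $\mathbb H$, $W$ is an increasing function of $x_N$ with limit $\gamma$. In both cases $f(\gamma)=0<\max_{[0,\gamma]}f$. A *threshold solution* is a bounded solution that neither vanishes nor spreads.

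### Previous results

- **The line.** For compactly supported data, Zlatoš [Z] proved sharp thresholds for indicator functions, and Du and Matano [DM] proved convergence and sharp thresholds in general. For continuous data in $X$, Matano and Poláčik [MP] proved sharpness for bistable $f$ and convergence for generic $f$, using zero-number arguments. Convergence can fail for sign-changing data [P3].
- **The half-line.** Following [FF], Chen, Lou, Zhou and Giletti [CLZG] proved sharpness for bistable $f$ and compactly supported data. They also found the logarithmic drift of the threshold solution.
- **$\mathbb R^N$, special data.** Convergence is known for compactly supported data [BJP, DP], for solutions that decay at infinity uniformly in time [FP], and for radial data [P4]. Sharpness is known for compactly supported data [P2] and, under a condition on the set of ground states, for radially decreasing data [MZ].
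- **$\mathbb R^N$, general data.** Feireisl [Fe] asked whether a solution can split into several bumps that drift apart. Restrepo [R] recently gave a partial answer. He excluded splitting for $N\ge3$ and $H^1$ data, when the ground state is unique and nondegenerate and $f$ satisfies further structural conditions.
- **$\mathbb H$.** Berestycki and Graham [BG] studied steady states and spreading. I know of no description of threshold solutions for $N\ge2$.

### New results

**Theorem A.** *Let $\Omega=\mathbb R^N$ and suppose all zeros of $f$ are simple. Then every bounded solution of (1.1) converges locally uniformly to a steady state. The limit is $\gamma$ or $\gamma+U(\cdot-x_0)$, where $f(\gamma)=0>f'(\gamma)$ and $U$ is a ground state for $f(\gamma+\cdot)$.*

**Theorem B.** *Let $\Omega=\mathbb R^N$, with no further assumption on $f$, and let $u$ be a threshold solution.*

1. *$u$ converges uniformly to a single translate of a ground state.*
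2. *If $\bar u_0\in X$, $\bar u_0\ge u_0$ and $\bar u_0\not\equiv u_0$, then the solution with datum $\bar u_0$ spreads or is unbounded.*

Thus a bounded nonnegative solution never resolves into several bumps, whatever the set of ground states looks like.

**Theorem C.** *Let $\Omega=\mathbb H$, let $f\in C^2$, and let $u$ be a threshold solution. Then statement 2 of Theorem B holds, and exactly one of the following occurs.*

- **Pinning.** *The orbit of $u$ is precompact in $L^\infty$, and its limit points are positive steady states that decay at infinity.*
- **Escape.** *There are ground states $U^t$, lying in a compact set, and points $p(t)=(p'(t),Z(t))$ such that $\|u(\cdot,t)-U^t(\cdot-p(t))\|_\infty\to0$, $p'(t)$ converges, and*
$$Z(t)=\tfrac12\ln t-\tfrac{N-1}4\ln\ln t+O(1).$$

*Escape is impossible if $b\ge1$. Pinning is impossible if $b<b_0$, where $b_0>0$ depends only on $N$ and $\max_{[0,\sup u]}|f'|$.*

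*If the set of central values $U(0)$ of ground states contains no interval, then in the escape case one can take $U^t=U$ fixed, and*
$$Z(t)=\frac12\ln t-\frac{N-1}4\ln(2\pi\ln t)+\frac12\ln\Big(\frac{1-b}{1+b}\,\frac{a_U^2}{m_U}\Big)+o(1), \tag{1.2}$$
*where $a_U=\int_{\mathbb R^N}e^{-x_N}(f(U)+U)\,dx>0$ and $m_U=\|\partial_1U\|_2^2$.*

Setting $N=1$ in (1.2) gives the formula of [CLZG]. Their law $\frac13\ln t$ at the critical value $b=1$ has no counterpart for $N\ge2$.

**Corollary D.** *Let $f<0$ on $(0,\alpha)\cup(1,\infty)$, $f>0$ on $(\alpha,1)$, $F(1)>0$ and $\inf f'>-\infty$, with $f\in C^2$ if $\Omega=\mathbb H$. For each $\phi\in X\setminus\{0\}$ there is $\sigma^*\in(0,\infty)$ such that the solution with datum $\sigma\phi$ vanishes for $\sigma<\sigma^*$, is a threshold solution for $\sigma=\sigma^*$, and spreads with $\gamma=1$ for $\sigma>\sigma^*$.*

Two half-space questions are left open: which data are pinned when $b_0\le b<1$, and whether a pinned solution has a single limit.

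### Method and quoted results

The main new tool is Proposition 3.1. It shows that the reflection inequality of Jones [J], which is exact for compactly supported data, survives for data in $X$ up to an exponentially small error. Its proof plays the positive part of a solution against the negative part, in the spirit of Poláčik [P1]. The use of the energy at the threshold is in the spirit of [MZ], and the final cut-off in Section 6 follows [DP].

Besides standard linear theory, we use two results.

- **[GNN].** If $f\in C^2$, every positive solution of $\Delta U+f(U)=0$ on $\mathbb R^N$ that tends to $0$ is a translate of a ground state, and $U'(r)<0$ for $r>0$.
- **[FP].** Let $g\in C^1$ with $g(0)=0>g'(0)$. Let $V\ge0$ be a bounded solution of $V_t=\Delta V+g(V)+h(x,t)$ on $\mathbb R^N\times(0,\infty)$, where a Hölder norm of $h$ on $\mathbb R^N\times(t,\infty)$ decays exponentially in $t$. Suppose $V$ is *localized*, meaning $\sup_tV(x,t)\to0$ as $|x|\to\infty$. Then $V$ converges uniformly to $0$ or to a translate of a ground state for $g$.

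## 2. Preliminaries

Let $0\le u\le M$. After modifying $f$ outside $[0,M]$, we have $|f'|\le K$. After a time shift, $u$, $\nabla u$, $D^2u$ and $u_t$ are bounded and uniformly Hölder continuous for $t\ge0$. Constants $c,C$ may depend on $u$.

Set $\mu=0.9$, and fix $\delta\in(0,1)$ with $-1.1\le f'\le-\mu$ on $[0,2\delta]$. If $u\le2\delta$ at some time, then $u$ decays exponentially. So vanishing is an open condition, and a nonvanishing solution has $\max u(\cdot,t)>2\delta$ for all $t$. The *active set* is
$$A(t)=\{x\in\overline\Omega:u(x,t)\ge\delta\}.$$

Suppose $w_t=\Delta w+c(x,t)w$ with $|c|\le K$ and homogeneous boundary conditions, and let $P_\tau$ be the corresponding heat semigroup. Then
$$w(t+\tau)\ge e^{-K\tau}P_\tau w^+(t)-e^{K\tau}P_\tau w^-(t). \tag{2.1}$$
In particular $u\to0$ as $|x|\to\infty$, locally uniformly in $t$.

The functions $\frac\delta2e^{-\mu t}+Ce^{(K+1)t-x\cdot e}$ are supersolutions, for unit vectors $e\in\overline\Omega$. Hence
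$$u(x,t)\le\tfrac\delta2e^{-\mu t}+Ce^{(K+1)t-|x|}. \tag{2.2}$$

Finally, if $A(t-s)\subset B_{C+s/10}(p)$ for $0\le s\le t$, then
$$u(x,t)\le Me^{-\mu t}+C_0e^{-\frac34|x-p|}. \tag{2.3}$$
To see this, apply Duhamel's formula to $u_t-\Delta u+\mu u\le C\mathbf 1_{A(t)}$. The kernel of $P_s$ is at most twice the Gaussian, so
$$P_s\mathbf 1_{B_r(p)}(x)\le2e^{\frac9{16}s-\frac34(|x-p|-r)}.$$
The time integral converges because $\frac9{16}+\frac3{40}<\mu$. In particular, $u$ is localized if the sets $A(t)$ are uniformly bounded.

## 3. Reflection with exponentially small errors

Call a unit vector $e$ *admissible* if it is parallel to $\partial\Omega$. On $\mathbb R^N$ all unit vectors are admissible. Let $x^\lambda$ be the reflection of $x$ in the plane $\{x\cdot e=\lambda\}$, and put
$$\Sigma=\Omega\cap\{x\cdot e>\lambda\},\qquad w^\lambda(x,t)=u(x^\lambda,t)-u(x,t),\qquad m(e,\lambda,t)=\sup_\Sigma\,(w^\lambda)^-(\cdot,t).$$
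The function $w^\lambda$ vanishes on the plane and satisfies (2.1) in $\Sigma$.

**Proposition 3.1.** *Let $u$ be a bounded solution, and assume one of the following:*

*(I) $u$ does not vanish and $\max_{A(t)}|x|=o(t)$;*

*(II) $\Omega=\mathbb R^N$ and the zeros of $f$ are simple.*

*Then there are $\Lambda,c>0$ such that $m(e,\lambda,t)\le e^{-ct}$ for all admissible $e$, all $\lambda\ge\Lambda$ and all $t\ge0$.*

In case (II) we must prevent $u$ from forming a plateau at an unstable zero. The next lemma does this.

**Lemma 3.2.** *Let $f(\alpha)=0<f'(\alpha)$, $\vartheta>0$ and $|e|=1$. Put $\Phi_V(t)=|V(0,t-1)-\alpha|+|\nabla V(0,t)|$. For all sufficiently small $\Phi_0>0$, no solution $0\le V\le M$ on $\mathbb R^N\times(-\infty,0]$ has both of the following properties:*

- *$V$ is nonincreasing in every direction $e'$ with $|e'-e|\le\vartheta$;*
- *$\Phi_V(t)\ge\Phi_V(0)=\Phi_0$ for all $t\le0$.*

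*Proof.* Suppose $V_j$ are such solutions with $\Phi_0=\Phi_j\to0$, and set $v_j=(V_j-\alpha)/\Phi_j$. The function $q_j=-\partial_ev_j$ solves a linear equation with bounded coefficient. It satisfies $|\nabla v_j|\le Cq_j$ and $q_j(0,0)\le1$.

By Harnack's inequality and interior estimates, $\nabla v_j$ and $D^2v_j$ are locally bounded in $\{t<0\}$. So is $v_j$, because $|v_j(0,-1)|\le1$ and $|\partial_tv_j|\le|\Delta v_j|+K|v_j|$. A subsequence converges to a solution of $v_t=\Delta v+f'(\alpha)v$ with
$$|v(0,t-1)|+|\nabla v(0,t)|\ge1\qquad(t<0). \tag{3.1}$$

Now $\tilde v=e^{-f'(\alpha)t}v$ solves the heat equation, and $\tilde q=-\partial_e\tilde v\ge c|\nabla\tilde v|$. The scale-invariant Harnack inequality gives $\tilde q(x,t)\le C\tilde q(0,-1)$ for $|x|\le1$ and $t\le-2$. Thus $\nabla\tilde v(0,t)$ and $\Delta\tilde v(0,t)$ stay bounded as $t\to-\infty$, and $\tilde v(0,t)=O(|t|)$. The left side of (3.1) therefore tends to $0$, a contradiction. ∎

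*Proof of Proposition 3.1.* In case (I) let $\mathcal Z=\{0\}$. In case (II), modify $f$ above $\sup u$ and enlarge $M$ so that $f(M)<0$. Let $\mathcal Z$ be the set of stable zeros in $[0,M]$, and decrease $\mu,\delta$ so that $f'\le-\mu$ within distance $2\delta$ of $\mathcal Z$. In both cases put
$$\mathcal A(t)=\{x:\operatorname{dist}(u(x,t),\mathcal Z)\ge\delta\}.$$

The quantity $m$ never grows faster than $e^{Kt}$. It also has the following property.

**(D)** On a time interval where $m\le\delta$ and $w^\lambda\ge0$ on $\mathcal A(t)\cap\Sigma$, $m$ decays at least like $e^{-\mu t}$.

Indeed, wherever $w^\lambda<0$, both $u(x,t)$ and $u(x^\lambda,t)$ are within $2\delta$ of one point of $\mathcal Z$. So the coefficient in the equation for $w^\lambda$ is at most $-\mu$ there.

Fix constants $k,C_1,\theta$ with
$$K-\mu(k-1)\le-\mu k/2,\qquad C_1\ge6,\qquad (C_1-1)^2>8Kk^2,\qquad 3(N+3)\theta=\mu/4 .$$
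We then choose $\varepsilon$ small and, last, $t_0$ large. Define
$$R_n=\varepsilon t_n,\quad t_{n+1}=t_n+kR_n,\quad \eta_n=e^{-\theta t_n},\quad \Lambda_0=(K+3)t_0,\quad\Lambda_{n+1}=\Lambda_n+\eta_n .$$
The sequence $\Lambda_n$ is bounded. We prove by induction that
$$m(e,\lambda,t_n)\le\delta e^{-\mu t_n/2}\quad\text{for all admissible $e$ and all }\lambda\ge\Lambda_n. \tag{3.2}$$

By (2.2), $u<\delta$ for $|x|\ge\Lambda_0$ and $t\le t_0$. So (D) gives (3.2) for $n=0$. If (3.2) holds up to $n$ and $\varepsilon$ is small, the growth bound gives
$$m(e,\lambda,t)\le\delta e^{-\mu t/4}\qquad(\lambda\ge\Lambda_n,\ t\le t_{n+1}). \tag{3.3}$$
The induction therefore proves the proposition.

Assume (3.2) up to $n$. Fix $e$ and $\lambda\ge\Lambda_{n+1}$, and write $R=R_n$, $\eta=\eta_n$, $w=w^\lambda$. Let $\tau\in[R,kR]$ and $x\in\mathcal A(t_n+\tau)\cap\Sigma$. By (2.2), $|x|\le Ct_n$. We will show that $w(x,t_n+\tau)\ge0$.

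**Step 1: $w(\cdot,t_n)>\eta^3$ somewhere in $\Sigma\cap B_{C_1R}(x)$.**

Suppose not. Functions in this step are evaluated at time $t_n$ unless stated otherwise. Let $y\in\overline\Sigma$ with $y+2\eta e\in B_{C_1R}(x)$. Since $(y+2\eta e)^\lambda=y^{\lambda-\eta}$, (3.2) gives
$$u(y)-u(y+2\eta e)=w^\lambda(y+2\eta e)-w^{\lambda-\eta}(y)\le2\eta^3. \tag{3.4}$$

*Case (I).* For large $t_0$ we have $A(t)\subset B_R$ for $t\le t_{n+1}$, so $\lambda\le R$. Take a maximum point of $u$. Either it or its reflection is a point $y\in\overline\Sigma\cap B_{3R}$ with $u(y)\ge2\delta-\eta^3$. After at most $R/\eta$ steps of $2\eta e$ we are outside $B_R$, where $u<\delta$. By (3.4), $\delta\le\eta^3+2R\eta^2$. This is false for large $t_0$.

*Case (II).* We first show that $u$ is almost constant on $B=B_{(C_1-1)R}(x)$. Let $y,y'\in\overline\Sigma\cap B$ with $|y-y'|\le t_n^{-2}$. Put $y''=y'+2j\eta e$, where $j$ is an integer with $1\le2j\eta\le2$. By (3.4), $u(y'')\ge u(y')-2\eta^2$.

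The direction $e'$ of $y''-y$ satisfies $|e'-e|\le Ct_n^{-2}$. So the plane bisecting $y$ and $y''$ is $\{z\cdot e'=\lambda'\}$ with $\lambda'\ge\lambda-C/t_n+1/4\ge\Lambda_n$. By (3.2), $u(y)\ge u(y'')-\eta^3$.

Chaining such pairs bounds the oscillation of $u$ on $\overline\Sigma\cap B$. The rest of $B$ reflects into $\Sigma\cap B$, where $|w|\le\eta^3$. Therefore
$$\operatorname{osc}_Bu(\cdot,t_n)\le Ct_n^3\eta^2 .$$

Let $\xi'=f(\xi)$ with $\xi(0)=u(x,t_n)$. By (2.1),
$$|u(x,t_n+\tau)-\xi(\tau)|\le Ce^{KkR}\big(t_n^3\eta^2+e^{-(C_1-1)^2R/(8k)}\big).$$
For small $\varepsilon$, the right side tends to $0$ as $t_0\to\infty$.

Suppose now that Step 1 fails for a sequence of values $t_0\to\infty$. Then $\tau\to\infty$, while $\xi(\tau)$ stays away from the stable zeros. So, along a subsequence, $\xi(0)$ tends to an unstable zero $\alpha$. Put $y=x+Re$ and
$$\Phi(t)=|u(y,t-1)-\alpha|+|\nabla u(y,t)|.$$
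The oscillation bound gives $\Phi(t_n+1)\to0$. On the other hand, $\Phi\ge\delta$ on $[1,t_0]$, because $|y|\ge\Lambda_0$.

There is $\vartheta=\vartheta(\varepsilon)>0$ such that $y\cdot e'\ge\Lambda_n+R/2$ whenever $|e'-e|\le\vartheta$. Take $\Phi_0<\delta$ as in Lemma 3.2, and let $s\in(t_0,t_n+1]$ be the first time at which $\Phi=\Phi_0$. After a rotation that makes $e$ a fixed vector, a subsequence of $u(y+\cdot,s+\cdot)$ converges to a solution $V$ on $\mathbb R^N\times(-\infty,0]$. By (3.3), $V$ is nonincreasing in all those directions $e'$. This contradicts Lemma 3.2.

**Step 2: $w(x,t_n+\tau)\ge0$.**

By Step 1 and the Lipschitz bound, $w(\cdot,t_n)\ge\eta^3/2$ on a ball of radius $c\eta^3$. We can take this ball within distance $C_1R+1$ of $x$ and at distance at least $c\eta^3$ from $\partial\Sigma$.

The heat kernel of $\Sigma$ is a product of one-dimensional kernels. For $\tau\ge1$, the Dirichlet factor satisfies
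$$\frac{e^{-(s-r)^2/4\tau}}{\sqrt{4\pi\tau}}\big(1-e^{-sr/\tau}\big)\ge\frac{e^{-(s-r)^2/4\tau}}{\sqrt{4\pi\tau}}\,\frac{\min(s,1)\min(r,1)}{2\tau}.$$
On $\mathbb H$ there is also a Robin factor. In unit time it carries mass at least $c$ from $x_N$ to $[x_N+1,x_N+2]$, and afterwards it dominates the Dirichlet kernel. When $b=0$ we use here that $x_N\ge c$ on the active set.

Put $d=\min(x\cdot e-\lambda,1)$. Since $P_\tau1(x)\le d$, inequality (2.1) gives
$$w(x,t_n+\tau)\ge d\,\big(e^{-CR}\eta^{3(N+3)}-e^{KkR}e^{-\mu t_n/2}\big),$$
where $C$ does not depend on $\varepsilon$, $t_0$ or $n$. Since $\eta^{3(N+3)}=e^{-\mu t_n/4}$, this is nonnegative if $(C+Kk)\varepsilon\le\mu/4$.

**Step 3.** By Step 2 and (3.3), property (D) applies on $[t_n+R,t_{n+1}]$. Hence
$$m(e,\lambda,t_{n+1})\le e^{KR-\mu(k-1)R}\,m(e,\lambda,t_n)\le\delta e^{-\mu t_{n+1}/2}.\qquad∎$$

## 4. Solutions whose energy is bounded below

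The energy of $u$ may be infinite, so we cut off. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
$$v=\chi(|x|-(K+3)t)\,u,\qquad\rho=\Delta v+f(v),$$
$$E(t)=\int_\Omega\mathfrak e+\frac1{2b}\int_{\partial\Omega}v^2,\qquad\mathfrak e=\tfrac12|\nabla v|^2-F(v).$$
Terms with the factor $1/b$ are omitted if $b=0$ or $\Omega=\mathbb R^N$.

The function $v$ satisfies the boundary condition. By (2.2) and parabolic estimates, $v_t=\rho+h$ with $\|h\|_2\le Ce^{-t/2}$. Thus
$$E'(t)\le-\tfrac12\|\rho\|_2^2+Ce^{-t}. \tag{4.1}$$

Call $u$ *critical* if it is bounded, does not vanish, and $\inf_tE(t)>-\infty$. For a critical solution, the function $D(t)=\|\rho\|_2+e^{-t/4}$ satisfies
$$\int_0^\infty D^2\,dt<\infty,\qquad\|v_t\|_2\le CD. \tag{4.2}$$

**Lemma 4.1.** *Let $u$ be critical.*

*(a) The projections of $A(t)$ on the coordinate axes have uniformly bounded measure.*

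*(b) $\|u_t(\cdot,t)\|_\infty\to0$.*

*(c) For every $\varepsilon>0$, the Hausdorff distance between $A(s)$ and $A(t)$ is at most $C_\varepsilon+\varepsilon|t-s|$.*

*(d) The sets $A(t)$ are uniformly bounded in every admissible direction.*

*Proof.* (a) Let $\beta(s)=\min(s,2\delta-s)^+$ and $n(t)=\int\beta(v)^2$. Let $\Pi_i$ be the projection of $\{v\ge\delta\}$ on the $i$-th axis. For large $t$, $\{v\ge\delta\}=A(t)$.

Since $N\ge2$, each slice $\{x_i=s\}$ with $s\in\Pi_i$ contains a point where $v=\delta$. The Lipschitz bound then gives $|\Pi_i|\le Cn$. So it suffices to bound $n$.

Multiply the identity $\rho\,\partial_iv=\operatorname{div}(\partial_iv\,\nabla v)-\partial_i\mathfrak e$ by $\phi(x_i)=\int_0^{x_i}\mathbf 1_{\Pi_i}$ and integrate. The boundary term is $\frac1{2b}\int_{\partial\Omega}\phi'v^2$ if $i<N$, and zero if $i=N$. Since $\mathfrak e\ge0$ where $\phi'=0$, we get
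$$\int\phi'\,(\partial_iv)^2\le E+|\Pi_i|\,D\,\|\nabla v\|_2 .$$
Sum over $i$ and use that $E$ is bounded above:
$$\int_{\{v\ge\delta\}}|\nabla v|^2\le C+CnD\|\nabla v\|_2 .$$
Testing $\rho=\Delta v+f(v)$ against $\beta(v)$ gives
$$\int_{\{v<\delta\}}|\nabla v|^2+\mu n\le\int_{\{v\ge\delta\}}|\nabla v|^2+D\sqrt n .$$
These two inequalities and Young's inequality yield
$$\mu n\le C+Cn^2D^2+D\sqrt n.$$
So there is $n_0$ such that $nD^2\ge c$ whenever $n\ge n_0$. At such times
$$n'\le C\sqrt n\,D\le CnD^2 .$$
By (4.2) and Gronwall's inequality, $n$ is bounded.

(b) This follows from (4.2), (2.2) and the uniform continuity of $u_t$.

(c) For large $t$, each point where $u\ge\delta/2$ lies within a fixed distance $C_2$ of a point where $u>2\delta$. Otherwise, by (b), translates of $u$ would converge to a nonzero steady state with values in $[0,2\delta]$, and no such state exists.

Given $T$, part (b) now shows that $A(s)$ and $A(t)$ are within distance $C_2$ whenever $|t-s|\le T$ and $s,t$ are large. Take $T=C_2/\varepsilon$ and iterate.

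(d) By (c), case (I) of Proposition 3.1 applies. Let $e=\pm e_i$ be admissible, let $t$ be large, and suppose $u(y,t)>2\delta$ with $y\cdot e\ge\Lambda+\ell$. Then $u(y-se,t)\ge\delta$ for $0\le s\le\ell$. So $\ell\le C$ by (a). Every point of $A(t)$ is within $C_2$ of a point where $u>2\delta$, and (d) follows. ∎

On $\mathbb R^N$, part (d) and (2.3) show that a critical solution is localized. By [FP], we obtain:

**Corollary 4.2.** *On $\mathbb R^N$, every critical solution converges uniformly to a translate of a ground state.*

## 5. Sharpness

A *seed* is a continuous weak stationary subsolution $\psi\ge0$ of (1.1), not identically zero, with compact support. If $b=0$, we require the support to avoid $\partial\Omega$.

**Lemma 5.1.** *A bounded solution $u$ that lies above a seed $\psi$ at some time spreads. On $\mathbb R^N$ there is also $c>0$ with $\liminf_{t\to\infty}\inf_{|x|\le ct}u\ge\gamma$, where $\gamma$ is a zero of $f$ larger than $\max\psi$.*

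*Proof.* The solution $\underline u$ with datum $\psi$ increases to the least steady state $W\ge\psi$. By the strong maximum principle and Hopf's lemma, $W>\psi$ on $\operatorname{supp}\psi$. Hence $W(\cdot+h)\ge\psi$ for small $h$ parallel to $\partial\Omega$, and minimality gives $W(\cdot+h)\ge W$. So $W$ is constant on $\mathbb R^N$, and depends only on $x_N$ on $\mathbb H$.

On $\mathbb H$ we have $W'(0)>0$. For small $h>0$, the function $\min(W,W(\cdot+he_N))$ equals $W$ near the boundary, so it is a supersolution above $\psi$. Therefore $W$ increases, and its limit $\gamma$ is a zero of $f$.

If $f\le0$ on $[0,\gamma]$, then $\underline u\le P_t\psi\to0$, which is impossible. So $u$ spreads.

On $\mathbb R^N$, choose $T$ with $\underline u(\cdot,T)\ge\psi(\cdot-h)$ for all $|h|\le1$. Iterating gives $\underline u(h,nT+s)\ge\underline u(0,s)$ for $|h|\le n$. This proves the last claim. ∎

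We will use a standard source of seeds. Suppose $f(\gamma)=0$ and $F<F(\gamma)$ on $[0,\gamma)$. Minimize the energy over $\psi\in H_0^1(B_R)$ with $0\le\psi\le\gamma$. The minimizer solves the equation in $B_R$, and its energy is at most $-F(\gamma)|B_R|+O(R^{N-1})$. Letting $R\to\infty$, we see that
$$\text{there are seeds $\psi<\gamma$ with $\max\psi$ arbitrarily close to $\gamma$.} \tag{5.1}$$

Now consider the following property of a solution.

**(T)** Every sequence $t_j\to\infty$ has a subsequence along which $\|u(\cdot,t_j+s)-U(\cdot-p_j)\|_\infty\to0$, locally uniformly in $s$. Here either $p_j=0$ and $U$ is a positive decaying steady state on $\Omega$, with $b>0$ if $\Omega=\mathbb H$; or $\Omega=\mathbb H$, $p_j\cdot e_N\to\infty$ and $U$ is a ground state.

**Lemma 5.2.** *Let $u$ satisfy (T), and let $\bar u\ge u$ be a different bounded solution. Then $\bar u$ spreads.*

*Proof.* Let $\kappa(t)=\min_{A(t)}(\bar u-u)>0$. Choose $t_j\to\infty$ with $\kappa(t)\le2\kappa(t_j)$ for all $t\ge t_j$. Apply (T), and translate by $p_j$.

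The function $\partial_1U\in H^1$ changes sign, satisfies the boundary condition, and lies in the kernel of $\Delta+f'(U)$. So the top of the spectrum of this operator is positive. On a large ball $B$ containing $\{U\ge\delta/2\}$, intersected with the domain of $U$, there is therefore a positive eigenfunction $\varphi$ with
$$\Delta\varphi+f'(U)\varphi=2\nu\varphi,\qquad\nu>0 .$$
It vanishes on $\partial B$ and satisfies the Robin condition on the flat boundary, if there is one. Extend it by zero.

Each $A(t)$ contains a ball of fixed radius, so (2.1) gives
$$(\bar u-u)(\cdot,t_j+1)\ge c\,\kappa(t_j)\,\varphi. \tag{5.2}$$

Suppose $\kappa(t_j)\to0$ along a subsequence. For fixed $T$ and large $j$, the function $u(\cdot,t_j+1+s)+c\kappa(t_j)e^{\nu s}\varphi$ is a subsolution for $0\le s\le T$. Hence $\kappa(t_j+1+T)\ge c'e^{\nu T}\kappa(t_j)$, with $c'$ independent of $T$. For large $T$ this contradicts the choice of $t_j$.

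So (5.2) gives $\bar u(\cdot,t_j+1)\ge\Psi-o(1)$, where $\Psi=U+\varepsilon\varphi$ and $\varepsilon>0$ is small and fixed. We have $\Delta\Psi+f(\Psi)\ge\varepsilon\nu\varphi$ weakly.

For $0<\varepsilon'\ll\varepsilon$, the function $(\Psi-\varepsilon')^+$ is a seed. Indeed, where $\varepsilon'<\Psi\le2\delta$ we have $f(\Psi-\varepsilon')\ge f(\Psi)$. Where $\Psi>2\delta$ we have $\varphi\ge c$, which absorbs the loss $K\varepsilon'$. Subtracting $\varepsilon'$ also has the right sign in the boundary condition. For large $j$ this seed lies below $\bar u(\cdot,t_j+1)$, and Lemma 5.1 applies. ∎

**Proposition 5.3.** *Suppose every critical solution on $\Omega$ satisfies (T). Then the threshold solutions are exactly the critical ones, and statement 2 of Theorem B and Corollary D hold on $\Omega$.*

*Proof.* A critical solution does not spread, by Lemma 4.1(a).

Conversely, let $u$ be bounded and nonvanishing. Let $u^\sigma$ be the solution with datum $\sigma u_0$, for $0\le\sigma\le1$. It vanishes exactly for $\sigma$ in an interval $[0,\sigma^*)$, with $0<\sigma^*\le1$.

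Estimate (4.1) is uniform in $\sigma$. For $\sigma<\sigma^*$ the energy tends to $0$, so $E(t)\ge-Ce^{-t}$. By continuous dependence the same bound holds at $\sigma^*$. Thus $u^{\sigma^*}$ is critical. If $\sigma^*<1$, then $u$ spreads by Lemma 5.2. So every threshold solution is critical, and Lemma 5.2 gives statement 2.

For Corollary D it remains to show that the solution does not vanish for large $\sigma$. There $f(s)\ge-Ks$ for all $s\ge0$, so the solution at time $1$ is at least $\sigma e^{-K}P_1\phi$. For large $\sigma$ this exceeds a seed from (5.1). ∎

Corollary 4.2 gives (T) on $\mathbb R^N$. This proves **Theorem B**, and Corollary D on $\mathbb R^N$.

## 6. Proof of Theorem A

We use $\mu$ and $\delta$ from case (II) of Proposition 3.1. If $|y|\ge|x|+2\Lambda$, the plane bisecting $x$ and $y$ is at distance at least $\Lambda$ from the origin. Hence
$$u(y,t)\le u(x,t)+e^{-ct}\qquad\text{whenever }|y|\ge|x|+2\Lambda .$$
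Define
$$\gamma=\lim_{R\to\infty}\ \sup\{u(x,t):|x|\ge R,\ t\ge R\}.$$
It follows that there are $t_j,R_j\to\infty$ with
$$u(\cdot,t_j)\ge\gamma-o(1)\quad\text{on }B_{R_j}. \tag{6.1}$$
If $\gamma=0$, then $u$ is localized and [FP] applies. Assume $\gamma>0$.

**Step 1: $f(\gamma)=0$.** Compare $u$ with solutions of $\xi'=f(\xi)$ over a unit of time, using (2.1). If $f(\gamma)>0$, then (6.1) gives $u(\cdot,t_j+1)\ge\gamma+c$ on $B_{R_j/2}$. If $f(\gamma)<0$, then $u\le\gamma-c$ for all large $|x|$ and $t$. Both contradict the definition of $\gamma$.

**Step 2: $F<F(\gamma)$ on $[0,\gamma)$.** Otherwise the maximum of $F$ on $[0,\gamma]$ is attained at a stable zero $\gamma_0<\gamma$. Since zeros are simple, there is $\gamma_1>\gamma$ such that $F\le F(\gamma_0)$ on $[\gamma_0,\gamma_1]$, with equality at only finitely many points. For small $\varepsilon>0$, define $q\ge0$ on $[\gamma_0+\varepsilon,\gamma_1]$ by
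$$\tfrac12q(s)^2=F(\gamma_0+\varepsilon)-F(s)+\varepsilon(s-\gamma_0-\delta)^+ .$$
Then
$$q^2\ge\mu\big((s-\gamma_0)^2-\varepsilon^2\big)\ \text{ for }s\le\gamma_0+2\delta,\qquad q^2\ge2\big(F(\gamma_0)-F(s)\big)+\varepsilon\delta\ \text{ for }s\ge\gamma_0+2\delta .$$
So $q\ge c\sqrt\varepsilon$ for $s\ge\gamma_0+\delta$. By dominated convergence, $\int ds/q=o(\varepsilon^{-1/2})$.

Put $r_1=\varepsilon^{-1/4}$, and solve $\phi'=-q(\phi)$ with $\phi(r_1)=\gamma_1$. The solution reaches $\gamma_0+\varepsilon$, with zero slope, at a radius $r_2=o(\varepsilon^{-1/2})$. Continue it as a constant. On $(r_1,r_2)$,
$$\phi''+\frac{N-1}r\phi'+f(\phi)=\varepsilon\mathbf 1_{\{\phi>\gamma_0+\delta\}}-\frac{N-1}rq(\phi)\le0 .$$
So $\phi(|x|)$ is a supersolution in $\{|x|>r_1\}$.

Let $T=r_1/(K+3)$. For small $\varepsilon$, (2.2) gives $u(\cdot,T)\le\varepsilon$ on $\{|x|\ge r_1\}$. Also $u\le\gamma_1$ on $\{|x|=r_1\}$ for $t\ge T$. Comparison yields $\gamma\le\gamma_0+\varepsilon$, a contradiction.

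**Step 3: convergence.** By Step 2, $f'(\gamma)<0$. By (5.1), (6.1) and Lemma 5.1, there is $c>0$ such that $u\ge\gamma-\delta$ for $|x|\le4ct$ and large $t$. Also $u\le\gamma+\delta$ for large $|x|$ and $t$.

In these two regions respectively, $(\gamma-u)^+$ and $(u-\gamma)^+$ are subsolutions of $\partial_t-\Delta+\mu$. Exponential barriers on cylinders of size proportional to $t$ give $\nu>0$ such that, for large $t$,
$$u\ge\gamma-e^{-\nu t}\ \text{ for }|x|\le3ct,\qquad u\le\gamma+e^{-\nu t}\ \text{ for }|x|\ge ct .$$

Set $V=\chi(|x|-2ct)\,(u-\gamma+e^{-\nu t})$ for large $t$. This function is nonnegative and bounded, and it is localized by the definition of $\gamma$. It solves $V_t=\Delta V+f(\gamma+V)+h$, where $h$ is exponentially small in $L^\infty$ and bounded in a Hölder norm. By interpolation, $h$ is exponentially small in a weaker Hölder norm. By [FP], $V$ converges uniformly to $0$ or to a translate of a ground state for $f(\gamma+\cdot)$. ∎

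## 7. Proof of Theorem C

Let $\Omega=\mathbb H$ and $f\in C^2$, with $\mu,\delta$ as in Section 2. Let $u$ be critical. We prove the alternative of Theorem C for $u$. Together with Lemma 4.1(b), this alternative implies (T). Proposition 5.3 then completes the proofs of Theorem C and Corollary D.

By Lemma 4.1(d), $A(t)\subset\{|x'|\le R_2\}$ for some $R_2$. Put $z(t)=\max_{A(t)}x_N$. Integrating $\rho\,\partial_Nv$ gives the boundary force
$$J[v]:=-\int_{\mathbb H}\rho\,\partial_Nv=\frac12\int_{\partial\mathbb H}\big((\partial_Nv)^2-|\nabla'v|^2+2F(v)\big). \tag{7.1}$$

### 7.1 Bounded height

If $z$ is bounded, then $u$ is localized, and pinning occurs by Lemma 4.1(b). Each limit point $U$ decays exponentially and has $J[U]=0$. For $b=0$ this contradicts Hopf's lemma.

Let $b>0$. We have $U=P_1U+\int_0^1P_sf(U)\,ds$ and $P_sU\le e^{Ks}U$. If $P'_s$ is the heat semigroup in $x'$, then $|\nabla'P_sg|\le Cs^{-1/2}P'_sP_s|g|$. Hence
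$$\|\nabla'U\|_{L^2(\partial\mathbb H)}\le C(N,K)\|U\|_{L^2(\partial\mathbb H)}.$$
Now $J[U]=0$ gives $b^{-2}\le C(N,K)^2+K$. This is the bound $b\ge b_0$.

From now on $z$ is unbounded.

### 7.2 There is only one bump

Let $x_j\in A(t_j)$ with $x_j\cdot e_N\to\infty$. By Lemma 4.1, a subsequence of $u(x_j+\cdot,t_j)$ converges to a positive steady state $U$ on $\mathbb R^N$ with $|\{U>\delta\}|\le C$. The set $\{U\ge2\delta\}$ is then bounded, so $U$ decays. By [GNN], $U$ is a translate of an element of
$$\mathcal K=\{\text{ground states }U\le M\text{ with }|\{U\ge\delta\}|\le C\}.$$
The elements of $\mathcal K$ decay uniformly, and $\mathcal K$ is compact in $H^1\cap L^\infty$. So there is $R_1$ with the following gap property.

**(G)** For every $L$, if $x\in A(t)$ and $x_N$ is large enough, then $A(t)\cap \overline{B_L}(x)\subset B_{R_1}(x)$.

Call $t$ *simple* if $\operatorname{diam}A(t)\le R_1$. Let $R_0$ bound the Hausdorff distance between $A(s)$ and $A(t)$ for $|t-s|\le1$. Applying (G) with $L=R_1+2R_0$ gives:

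**(S)** On a time interval where $z$ is large enough, either all times are simple or none is.

**Lemma 7.1.** *There are simple times at which $z$ is arbitrarily large.*

*Proof.* Put $L=R_0+R_1$ and let $\lambda\to\infty$. Reflect in the plane $\{x_N=\lambda\}$, and consider $w=u(x^\lambda,t)-u(x,t)$ in the slab $S=\{\lambda<x_N<2\lambda\}$. Let $t_*$ be the supremum of the times up to which
$$z(t)\le\lambda+L\qquad\text{and}\qquad w\ge0\ \text{ on }A(t)\cap S. \tag{7.2}$$
Then $t_*<\infty$, and $z(t_*)\ge\lambda$ by upper semicontinuity. By Lemma 4.1(c), $t_*/\lambda\to\infty$, and $z\ge\lambda/2$ on $[t_*-\lambda,t_*]$.

Suppose $t_*$ is not simple. We show that (7.2) then holds up to $t_*+\frac12$, which is a contradiction.

*The first condition.* If $t<t_*$ and $x\in A(t)\cap S$, then $x^\lambda\in A(t)$. By (G), $x_N\le\lambda+R_1/2$. So $z\le\lambda+L$ up to time $t_*+\frac12$.

*The negative part.* Up to that time, comparison gives
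$$u\le\delta e^{-\mu t}+\delta e^{-0.9(x_N-\lambda-L)}\qquad(x_N\ge\lambda+L). \tag{7.3}$$
Put $\Theta=\delta e^{-\mu t}+\delta e^{0.9(L+x_N-3\lambda)}$. This is a supersolution of $\partial_t-\Delta+\mu$. By (7.3), $w\ge-\Theta$ on the parabolic boundary of the slab. As in (D), it follows that $w\ge-\Theta$ for $t\le t_*$. The growth bound then gives $w\ge-C\Theta$ for $t\le t_*+\frac12$.

*The positive part.* Let $s=t_*-2-\lambda/2$. By (S), $s$ is not simple. By (G) and the horizontal bound, there is $y\in A(s)$ with $\lambda-y_N\to\infty$. By (7.3), $w(\cdot,s)\ge\delta/2$ on a ball of fixed size in $S$ near $y^\lambda$.

Choose $r$ so that the first Dirichlet eigenvalue of $B_r$ is $0.1$, and let $\varphi$ be the positive eigenfunction. Put
$$\xi_0=(R_2+2r)e_1+(y^\lambda_N-2r)e_N,\qquad\xi_1=(R_2+2r)e_1+(\lambda+2r)e_N .$$
Since $w\ge-o(1)$ in $S\times[s,s+1]$, comparison in a slab of fixed width gives $w(\cdot,s+1)\ge c$ on $B_r(\xi_0)$.

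In $\{|x'|>R_2\}$ the coefficient in the equation for $w$ lies in $[-1.1,-\mu]$. So there, for $t\le t_*$, $w+\Theta$ is a nonnegative supersolution of $\partial_t-\Delta+1.1$. Let $\xi(t)$ move from $\xi_0$ to $\xi_1$ during $[s+1,t_*-1]$ with constant velocity $\mathbf v$. Then $|\mathbf v|\le2$, and
$$c\,\varphi(x-\xi(t))\exp\big(-\tfrac12\mathbf v\cdot(x-\xi(t))-2.2\,(t-s-1)\big)$$
is a subsolution in the moving ball $B_r(\xi(t))$.

At bounded distance from the plane, and for $t\ge t_*-1$, we have $\Theta\le Ce^{-1.8\lambda}$. Hence
$$w(\cdot,t_*-1)\ge ce^{-1.1\lambda}\quad\text{on }B_{r/2}(\xi_1).$$

*The second condition.* In a slab of fixed width above the plane, and for $t\ge t_*-1$, split $w$ into the solutions generated by the positive and negative parts of its parabolic boundary values. Hopf's lemma for the first and the boundary gradient estimate for the second give
$$w\ge\big(ce^{-1.1\lambda}-Ce^{-1.8\lambda}\big)(x_N-\lambda)\ge0$$
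for $|x'|\le R_2$, $\lambda\le x_N\le\lambda+L$ and $t_*\le t\le t_*+\frac12$. So (7.2) persists. ∎

### 7.3 The motion of a single bump

In this subsection $t$ ranges over simple times, and $o(1)$ refers to $z(t)\to\infty$.

By Lemma 4.1(c), estimate (2.3) holds for any $p$ at bounded distance from $A(t)$. By compactness there are $U=U^t\in\mathcal K$ and a centre $p$, unique up to $o(1)$, such that
$$\|v-U(\cdot-p)\|_{H^1\cap L^\infty(\mathbb H)}=o(1). \tag{7.4}$$

Put $g(s)=f(s)+s=O(s^2)$. We check that $a_U>0$. The function $Y(s)=\int U(x',s)\,dx'$ solves $-Y''+Y=\int g(U)\,dx'$, so $e^sY(s)\to a_U/2$ as $s\to\infty$. It is also a positive decaying solution of $Y''=(1+O(e^{-cs}))Y$, so this limit is positive. By compactness, $a_U$ and $m_U$ lie between positive constants on $\mathcal K$.

**Lemma 7.2.** *Let $\omega(Z)=(4\pi Z)^{-(N-1)/2}e^{-2Z}$. On intervals of simple times where $z$ is large, the centre $p=(p',Z)$ can be chosen $C^1$ in $t$, with $|\dot p'|\le CD^2$. For each $\varepsilon>0$, once $z$ is large enough,*
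$$\Big|\dot Z-\frac{1-b}{1+b}\,\frac{a_U^2}{2m_U}\,\omega(Z)\Big|\le\varepsilon\,\omega(Z)+C_\varepsilon D^2. \tag{7.5}$$
*If $b=1$, then also $\dot Z\le CZD^2$.*

*Proof.* **Choice of the centre.** Fix $i$. If $i<N$, let $V=v$ on $\mathbb H$. If $i=N$, let $V=\zeta(x_N)v$ on $\mathbb R^N$, where $\zeta$ is smooth, $\zeta=0$ for $x_N\le\frac12$ and $\zeta=1$ for $x_N\ge1$. Let $x^\lambda$ denote reflection in $\{x_i=\lambda\}$, and put
$$\Psi(\lambda,t)=\int V(x^\lambda,t)\,\partial_iV(x,t)\,dx,\qquad w=V(x^\lambda,t)-V(x,t).$$
Differentiating and integrating by parts gives
$$\partial_\lambda\Psi=-2\int\partial_iV\,(\partial_iV+\partial_iw),\qquad\partial_t\Psi=-2\int V_t\,(\partial_iV+\partial_iw).$$
By (7.4) and the implicit function theorem, $\Psi(\cdot,t)$ has a unique zero near the $i$-th coordinate of the centre, and the two differ by $o(1)$. Take this zero as $p_i(t)$, and set $\lambda=p_i$. Then $\int w\,\partial_iV=0$, and
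$$(m_U+o(1))\,\dot p_i=-\int V_t\,\partial_iV+O(D\|w\|_{H^1}). \tag{7.6}$$

**The odd part.** We claim that
$$\|w\|_{H^1}\le C\|\Delta V+f(V)\|_2. \tag{7.7}$$
We have $\|\Delta w+cw\|_2\le2\|\Delta V+f(V)\|_2$, with a coefficient $c=f'(U(\cdot-p))+o(1)$ uniformly. If (7.7) fails along a sequence, normalize $\|w\|_{H^1}=1$ and translate by $p$. A weak limit is odd in $x_i$, lies in the kernel of $\Delta+f'(U)$ for some $U\in\mathcal K$, and is orthogonal to $\partial_iU$.

On $\{x_i>0\}$ the function $\partial_iU$ has one sign. So it is the principal Dirichlet eigenfunction there, and it spans the odd kernel. The weak limit is therefore zero. Testing the equation against $w$, and using that $c\le-\mu/2$ outside a fixed ball, gives $\|w\|_{H^1}\to0$. This contradiction proves (7.7). The argument does not use nondegeneracy of $U$.

For $i<N$ we have $\int\rho\,\partial_iv=0$, so (7.6) gives $|\dot p_i|\le CD^2$.

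For $i=N$, put $Q=\|v\|_{H^1(0<x_N<1)}$. Then $\|\Delta V+f(V)\|_2\le C(D+Q)$, and (7.1) and (7.6) give
$$(m_U+o(1))\,\dot Z=J[v]+O(D^2+DQ). \tag{7.8}$$

**The force.** We treat $-\Delta v+v=g(v)-\rho$ as an elliptic equation at each fixed time. Put $g_1=g\big(\min(v,C_0e^{-\frac34|x-p|})\big)$. By (2.3),
$$|g_1|\le Ce^{-\frac32|x-p|},\qquad\|g(v)-g_1\|_2\le CD .$$
Let $v_1$ solve $-\Delta v_1+v_1=g_1$ with the boundary condition of (1.1). Then $\|v-v_1\|_{H^2}\le CD$.

Take the Fourier transform in $x'-p'$, and put $k=\sqrt{1+|\xi|^2}$. Then
$$\hat v_1(\xi,s)=\frac1{2k}\int_0^\infty\Big(e^{-k|s-y|}+\frac{bk-1}{bk+1}e^{-k(s+y)}\Big)\hat g_1(\xi,y)\,dy,$$
and $\|\hat g_1(\cdot,y)\|_{L^2\cap L^\infty}\le Ce^{-\frac54|y-Z|}$.

Let $0\le s\le1$. The frequencies $k\ge\frac98$ contribute $O(e^{-9Z/8})$ to the $L^2_\xi$ norms of $k\hat v_1$ and $\partial_s\hat v_1$. For $k\le\frac98$, both functions are $O(e^{-kZ})$ pointwise, and
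$$\partial_s\hat v_1(\xi,0)=\frac{e^{-kZ}}{1+bk}\,a(\xi),\qquad a(\xi)=\int_{\mathbb H}e^{-\mathrm i\xi\cdot(x'-p')-k(x_N-Z)}g_1\,dx .$$
In this range $a(\xi)$ is uniformly Lipschitz, and $a(0)=a_U+o(1)$.

Laplace's method gives
$$(2\pi)^{1-N}\!\int e^{-2kZ}d\xi\sim\omega,\qquad(2\pi)^{1-N}\!\int|\xi|^2e^{-2kZ}d\xi\sim\frac{N-1}{2Z}\,\omega .$$
By Plancherel's identity and the trace theorem, $Q\le C(\sqrt\omega+D)$, and
$$\|\partial_Nv\|_{L^2(\partial\mathbb H)}=\frac{a_U+o(1)}{1+b}\sqrt\omega+O(D),\qquad\|\nabla'v\|_{L^2(\partial\mathbb H)}=\frac{b\,a_U+o(1)}{1+b}\sqrt{\frac{(N-1)\,\omega}{2Z}}+O(D).$$

By (2.3), $\int_{\partial\mathbb H}v^3\le Ce^{-17Z/8}+CD^2$. Since $2F(v)=-v^2+O(v^3)$, the boundary condition gives
$$2J[v]=(1-b^2)\|\partial_Nv\|^2_{L^2(\partial\mathbb H)}-\|\nabla'v\|^2_{L^2(\partial\mathbb H)}+o(\omega/Z)+O(D^2).$$
Inserting this in (7.8) and using Young's inequality proves (7.5).

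If $b=1$, then $J[v]\le-c\,\omega/Z+CD^2$, because $N\ge2$. Also $D\sqrt\omega\le\varepsilon\omega/Z+C_\varepsilon ZD^2$. So (7.8) gives $\dot Z\le CZD^2$. ∎

### 7.4 Conclusion

Fix $H>\sup_{t\le1}z(t)$ so large that (S) and Lemma 7.2, with a small fixed $\varepsilon$, apply when $z\ge H$. By Lemma 7.1, choose a simple time $t_*$ with $z(t_*)$ as large as we wish. Let $I$ be the maximal interval containing $t_*$ on which $z\ge H$. All times in $I$ are simple, $|Z-z|\le C$ on $I$, and $z\le H+R_0$ near each finite endpoint of $I$.

If $b\ge1$, then $\dot Z\le CZD^2$ on $I$. Integrating from the left endpoint and using (4.2) bounds $z(t_*)$ independently of $t_*$. This is a contradiction, so $b<1$.

Then $\dot Z\ge-CD^2$ on $I$, so $Z(t)\ge Z(t_*)-C$ for $t\ge t_*$ in $I$. Hence $I$ is unbounded. The function $Z+C\int_0^tD^2$ is nondecreasing and unbounded, so $Z\to\infty$. By (4.2) and Lemma 7.2, $p'(t)$ converges.

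Write $\Gamma(t)=\frac{1-b}{1+b}\frac{a_U^2}{2m_U}$ with $U=U^t$. For each $\varepsilon$ and large $t$, (7.5) reads
$$\dot Z=(\Gamma+O(\varepsilon))\,\omega(Z)+\ell(t),\qquad\ell\in L^1 .$$
The function $\tilde Z=Z+\int_t^\infty\ell$ equals $Z+o(1)$ and satisfies $\dot{\tilde Z}=(\Gamma+O(\varepsilon))\,\omega(\tilde Z)$. Integrating, and then letting $\varepsilon\to0$, gives
$$\tfrac12(4\pi Z)^{(N-1)/2}e^{2Z}\sim\int_{t_*}^t\Gamma(s)\,ds .$$
Since $\Gamma$ lies between two positive constants, $Z=\frac12\ln t-\frac{N-1}4\ln\ln t+O(1)$. Together with (7.4) and (2.2), this is the escape alternative.

Finally, the limit points of $u(p(t),t)$ form an interval of central values $U(0)$, and $U(0)$ determines $U$. If the set of central values contains no interval, then $U^t$ converges. So does $\Gamma(t)$, and (1.2) follows. ∎
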